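\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\def\y{\mathbf y}
\def\m{\mathbf m}
\def\kk{\mathbf k}
\def\D{\mathcal D}
\def\HH{\mathcal H}
\def\K{\mathcal K}
\def\T{\mathcal T}
\def\PP{\mathcal P}
\def\pt{\mathrm{pt}}
\def\inv{\mathrm{inv}}
\def\sgn{\mathrm{sgn}}
\def\ADO{\mathrm{ADO}}
\def\NH{\mathrm{NH}}
\def\sA{\mathsf A}
\def\sB{\mathsf B}

\title{\bf A categorification of the colored Alexander polynomials at odd roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We categorify the colored Alexander (ADO) polynomials of knots in all odd orders. The resulting bigraded homology, well defined up to stabilization, detects the Seifert genus.
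\end{abstract}

\section{Introduction}

Quantum $\mathfrak{sl}_2$ at a primitive $2\ell$-th root of unity $\xi$ has a one-parameter family of $\ell$-dimensional representations. Akutsu, Deguchi and Ohtsuki~\cite{ADO} used it to define a knot invariant $\ADO_\ell(K;t)$, the colored Alexander polynomial. Its extension to links underlies the non-semisimple 3-manifold invariants of~\cite{CGP}. For $\ell=2$ it is the Alexander polynomial. This is the Euler characteristic of knot Floer homology~\cite{OS1,Ra}, which detects the Seifert genus~\cite{OS2}. As far as we know, no such homology has been constructed for any $\ell>2$.

Categorification at roots of unity goes back to the program of Crane and Frenkel~\cite{CF}. For a prime $p$, Khovanov and Qi~\cite{KQ} lifted the relation $E^p=0$ to the acyclicity of the nilHecke algebra $\NH_p$ under a suitable $p$-differential. Their method has led to categorifications of quantum $\mathfrak{sl}_2$~\cite{EQ} and of colored Jones polynomials~\cite{QRSW} at prime roots of unity. Representations with a free highest weight have been harder to reach; see~\cite{Gu} for recent work on their braiding.

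In this paper the relation $E^\ell=0$ is used to prove invariance under handle slides. We put $\ell-1$ points on each curve of a Heegaard diagram. When another strand slides over such a curve, the error term has $\ell$ parallel strands, so it carries an action of $\NH_\ell$ and vanishes. We obtain this vanishing from matrix factorizations of $\sum x_i^\ell$ in place of $p$-complexes, which allows any odd $\ell$.

The construction starts with diagrams made of arcs. Attach a variable $x_i$ to each $\alpha$-arc and a variable $u_j$ to each $\beta$-arc. Bigons give a differential, as in Heegaard Floer theory, while rectangles give relations
\[
(x_i+u_j)\,\y=\sum_{\text{rectangles from $\y$ to $\y'$}}\y' .
\]
These relations imply $\sum u_j^\ell=\sum x_i^\ell$, so we can tensor with a Koszul matrix factorization and take homology. A closed curve is then replaced by $\ell-1$ parallel lines that spiral around it.

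In this way a genus $g$ doubly pointed Heegaard diagram $\HH$ of a knot $K\subset S^3$ gives a bigraded vector space $V(\HH)$ over $\mathbb F_2$. Each bidegree is computed by an explicit finite complex. Let $\T$ be the genus one diagram of $S^3$, and let $\PP$ denote Poincar\'e series. We show that
\[
\PP_K(q,t):=\PP_{\HH}(q,t)\,/\,\PP_{\T}(q)^g
\]
is a knot invariant up to a power of $q$ (Theorem~\ref{thm-inv}). It is a Laurent polynomial in $t$ whose coefficients are rational functions of $q$. The differential has degree $\ell$, so the Euler characteristic is obtained by setting $q=\xi$, and
\[
\PP_K(\xi,t)\doteq \ADO_\ell(K;t)
\]
up to powers of $\xi$ and $t$ (Theorem~\ref{thm-ado}). Finally, the extreme $t$-degrees of $V(\HH)$ are exactly
\[
\pm(\ell-1)\,g(K),
\]
where $g(K)$ is the Seifert genus (Theorem~\ref{thm-genus}). In particular each of these homologies detects the unknot. The genus bound for $\ADO_\ell$ of L\'opez-Neumann and van der Veen~\cite{LV} follows on taking Euler characteristics.

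The theory has some limitations. The space $V(\HH)$ has infinite total dimension. We prove its invariance only as a graded vector space and up to tensor factors $V(\T)$, in the manner of the stable Heegaard Floer homology of~\cite{OSS}. We do not treat cobordism maps or even $\ell$.

Several ingredients come from earlier work. The potential and the vanishing of $\ell$ parallel strands are familiar from Khovanov--Rozansky homology and its colored version~\cite{KR,Wu}. Nice diagrams are due to Sarkar and Wang~\cite{SW}. The rectangle relation is modeled on Monk's rule in the form given by Fomin, Kirillov and Maeno~\cite{FK,KM}. Floer theories that count several points on a surface appear in~\cite{Ag,CHT}, and the role of a categorified $U^+$ in Heegaard Floer theory is developed in~\cite{MR}. We identify the Euler characteristic through the homological description of braid representations in~\cite{La,It,Ma,MW}. The proof of genus detection follows the strategy of Juh\'asz~\cite{Ju2}.

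\section{Arc diagrams and matrix factorizations}

Throughout, $\ell\ge3$ is odd, $N=\ell-1$ and $\Bbbk=\mathbb F_2$. We fix a primitive $2\ell$-th root of unity $\xi\in\mathbb C$ and put $\zeta=\xi^2$. Quantum integers are balanced, $[m]=(q^m-q^{-m})/(q-q^{-1})$, and are evaluated at $q=\xi$ in formulas involving $\xi$.

\subsection{The complex of a nice diagram}

\paragraph{Diagrams.} Let $\Sigma$ be a compact oriented surface with no closed component. A \emph{diagram} $\D=(\alpha,\beta)$ consists of two transverse families of curves. Each family is a finite set of disjoint embedded circles and arcs, and the arcs end on $\partial\Sigma$. We require the circles of both families together to be linearly independent in $H_1(\Sigma)$. A curve may be tangent to $\partial\Sigma$ at finitely many points, called \emph{touches}. The two families do not meet on $\partial\Sigma$.

A \emph{region} is a component of $\Sigma\setminus(\alpha\cup\beta)$. It is \emph{free} if it contains an interval of $\partial\Sigma$. The Euler measure $e(R)$ of a region is its Euler characteristic minus a quarter of its number of corners. A diagram is \emph{nice} if $e\ge0$ on all non-free regions, so that these are bigons and rectangles. Since $e$ is additive, a nice diagram stays nice when a curve is deleted.

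\paragraph{Generators and domains.} Suppose that both families consist of $n$ arcs. A \emph{generator} $\y$ is a set of $n$ crossings, one on each arc of each family. A \emph{domain} from $\y$ to $\y'$ is an integer combination $D$ of non-free regions whose boundary runs from $\y$ to $\y'$ along $\alpha$ and back along $\beta$. It is unique if it exists. Generators joined by domains form a \emph{sector}. A domain is \emph{positive} if all its multiplicities are nonnegative.

Let $\pt(D)$ be the sum, over the points of $\y$ and of $\y'$, of the mean multiplicity of $D$ in the four adjacent quadrants. The index $\mu=e+\pt$ is an additive integer~\cite{Li}. We grade each sector, up to a shift, by
\begin{equation}\label{eq-deg}
\deg\y'-\deg\y=2\,\pt(D)+2N e(D).
\end{equation}
We use two facts about nice diagrams.
\begin{itemize}
\item[(N1)] A nonzero positive domain has $e\ge0$ and $\mu\ge1$. Those with $\mu=1$ are the \emph{empty polygons}: embedded bigons and rectangles that meet the generators only at their corners.
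\item[(N2)] The operator that counts empty polygons squares to zero over $\Bbbk$.
\end{itemize}
For (N1) see~\cite{SW} and~\cite[Proposition 6.10]{OSS}; the proof involves only the regions covered by the domain. For (N2), close up each arc through a band attached to $\partial\Sigma$. This gives a nice admissible sutured diagram, and the operator is its Floer differential~\cite[Section 7]{Ju2}.

\paragraph{Rectangles as Dunkl operators.} Let $\D$ be nice, and let $C$ be the free $\Bbbk[x_1,\dots,x_n]$-module on the generators, with $\deg x_i=2$. Let $d$ count empty bigons. Let $\rho_{jk}=\rho_{kj}$ count empty rectangles with sides on $\beta_j$ and $\beta_k$. These operators have degrees $\ell$ and $2$. Put $X_j\y=x_i\y$ when $\y$ has a point in $\alpha_i\cap\beta_j$, and set
\[
u_j=X_j+\sum_{k\ne j}\rho_{jk}.
\]

\begin{prop}\label{prop-dunkl}
We have $d^2=0$. The $u_j$ commute with $d$ and with each other, and $f(u)=f(x)$ for every symmetric polynomial $f$.
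\end{prop}

\begin{proof}
The Euler measure splits (N2) into $d^2=0$, $[d,\sum\rho_{jk}]=0$ and $(\sum\rho_{jk})^2=0$. A generator matches the $\beta$-arcs with the $\alpha$-arcs. Bigons preserve the matching, and $\rho_{jk}$ composes it with the transposition $(jk)$. Sorting terms by their effect on the matching, we find that $\rho_{jk}$ commutes with $d$, that $\rho$'s with disjoint indices commute, and that
\[
\rho_{ij}\rho_{jk}+\rho_{jk}\rho_{ki}+\rho_{ki}\rho_{ij}=0,\qquad \sum_{j<k}\rho_{jk}^2=0 .
\]
In a term of $\rho_{jk}^2$ neither point returns to its starting place, since the second rectangle would then occupy the same corner as the first. So different pairs $\{j,k\}$ contribute to different matrix entries, and $\rho_{jk}^2=0$. Also $\rho_{jk}X_j=X_k\rho_{jk}$, and $\rho_{jk}$ commutes with the other $X_i$.

These are the defining relations of the extended Fomin--Kirillov algebra at $t=0$. In that algebra the Dunkl elements $u_j$ commute and have the same elementary symmetric polynomials as the $X_j$~\cite[Lemma 2.1, Corollary 2.1]{KM}.
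\end{proof}

Thus $C$ is the $\Bbbk[x,u]$-module generated by the $\y$, with one relation for each point $y\in\alpha_i\cap\beta_j$ of each $\y$:
\begin{equation}\label{eq-rel}
(x_i+u_j)\,\y=\sum\y' .
\end{equation}
The sum runs over the empty rectangles from $\y$ with a corner at $y$. This presentation is symmetric in the two families.

Put $\overline C=C/(x_1,\dots,x_n)C$. With $\theta_j$ of degree $\ell-2$ and $\theta_j^*$ the contraction, define
\[
\K(\D)=\overline C\otimes\Lambda(\theta_1,\dots,\theta_n),\qquad
\partial=d+\sum_j\bigl(u_j\theta_j+u_j^{N}\theta_j^*\bigr).
\]
Then $\partial$ has degree $\ell$ and $\partial^2=\sum u_j^\ell=0$. The complex is a direct sum over sectors. We write $H(\D)$ for its homology.

\subsection{Parallel arcs}

Arcs of one family are \emph{parallel} if each consecutive pair bounds a strip that contains no other arc of the family and that the other family crosses from side to side.

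\begin{lemma}\label{lem-nh}
If $\beta_1,\dots,\beta_r$ are parallel, then $\NH_r$ acts on $C$ with dots $u_1,\dots,u_r$. The action commutes with $d$ and the other variables. The same holds for $\alpha$, and the actions for different bunches commute.
\end{lemma}

\begin{proof}
Consider the strip between $\beta_j$ and $\beta_{j+1}$. Moving the two points of a generator across the strip is an involution $s$. In each orbit one generator $\y^+$ is joined to the other, $\y^-$, by an empty rectangle inside the strip, which we call \emph{thin}. Let $T$ count these thin rectangles, and put $\varsigma\y^-=\y^+$ and $\varsigma\y^+=0$. Then $\varsigma T+T\varsigma=1$.

We claim that if one of the four domains from $\y^\pm$ to $\mathbf v^\pm$ is positive, then so are the two with equal signs. All four agree outside the strip. At a given height let $m_0,m_1$ be the multiplicities on the two sides. Let $a,b\in\{0,1,2\}$ be the numbers of points of $\y$ and $\mathbf v$ on the two arcs below this height. Up to a common sign, $m_1-m_0=a-b$, and the multiplicity inside the strip exceeds $m_0$ by $\min(a,1)-\min(b,1)$ or by $\max(a,1)-\max(b,1)$ for the two choices of equal signs. So it lies between $m_0$ and $m_1$, which proves the claim.

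The two domains with equal signs have the same index and Euler measure. By (N1), $s$ matches the empty polygons from $\y^+$ to $\mathbf v^+$ with those from $\y^-$ to $\mathbf v^-$, exchanging $j$ and $j+1$. An empty polygon from $\y^+$ to $\mathbf v^-$ is thin, because the domain from $\y^+$ to $\mathbf v^+$ is then positive of index zero. Polygons from $\y^-$ to $\mathbf v^+$ compose to zero with $\varsigma$ on either side. Hence $\varsigma d=d\varsigma$ and $\varsigma R_k=R_{s(k)}\varsigma$, where $R_k$ counts the non-thin rectangles with a side on $\beta_k$.

Let $\delta$ be the divided difference in $u_j,u_{j+1}$. On the free $\Bbbk[x,u]$-module spanned by the generators put
\[
\tau_j(f\y)=\delta(f)\,\y+s(f)\,\varsigma\y .
\]
By the identities above, $\tau_j$ sends the relation (\ref{eq-rel}) for $\y^-$ to a relation for $\y^+$, and the relation for $\y^+$ to zero. So it descends to $C$. The operators $\varsigma$ act on each $S_r$-orbit of generators as the regular representation of the nilCoxeter algebra. The free module is therefore an induced $\NH_r$-module, and the $\tau_j$ satisfy the nilHecke relations.

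Finally, a swap in an $\alpha$-strip changes the order of the two points in a $\beta$-strip only if they are corners of a common thin square. In that case both composites of the two operators $\varsigma$ vanish. So different bunches give commuting actions.
\end{proof}

The next statement is our form of the relation $E^\ell=0$; compare~\cite{KQ}.

\begin{prop}\label{prop-vanish}
If a nice arc diagram has $\ell$ parallel arcs in one family, then $H(\D)=0$.
\end{prop}

\begin{proof}
Consider $\widetilde\K=C\otimes\Lambda(\theta)\otimes\Lambda(\eta_1,\dots,\eta_n)$ with differential $\partial+\sum_i(x_i\eta_i+x_i^N\eta_i^*)$. Its definition is symmetric in the two families. The projection onto $\K(\D)\,\eta_1\cdots\eta_n$ is a quasi-isomorphism. To see this, filter by the degree in $x$, minus the number of $\eta$'s, plus the area of the domain from a fixed generator. Only the Koszul differential $\sum x_i\eta_i$ survives in the associated graded complex.

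We may therefore assume that the parallel arcs are $\beta_1,\dots,\beta_\ell$. Let $S=\Bbbk[e_1,\dots,e_\ell]$ be the ring of symmetric polynomials in $u_1,\dots,u_\ell$. Since $\NH_\ell=\mathrm{End}_S\,\Bbbk[u_1,\dots,u_\ell]$, Lemma~\ref{lem-nh} gives $\widetilde\K\cong F\otimes_S M$. Here
\[
F=\Bbbk[u_1,\dots,u_\ell]\otimes\Lambda(\theta_1,\dots,\theta_\ell)
\]
is a free $S$-module, its differential $\partial_F$ squares to the power sum $p_\ell$, and the rest of the differential acts on $M$. Write $\partial_F$ as a matrix over $S$ and differentiate with respect to $e_\ell$. By Newton's formula,
\[
[\partial_F,\ \partial(\partial_F)/\partial e_\ell]=\partial p_\ell/\partial e_\ell=\ell=1 .
\]
So $\widetilde\K$ is contractible.
\end{proof}

\subsection{Isotopies}

In this subsection isotopies fix a neighborhood of $\partial\Sigma$. A \emph{finger move} pushes a curve along an embedded path that is otherwise disjoint from its family. It is a composite of \emph{elementary} moves, each creating one small bigon. A \emph{refinement} is the result of a sequence of finger moves, up to ambient isotopy. The first two lemmas allow circles. The first is a variant of the algorithm of~\cite{SW} that needs no handle slides.

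\begin{lemma}\label{lem-nice}
Suppose that every circle touches $\partial\Sigma$ on both of its sides. Then $\D$ has a nice refinement. Let $\alpha^0\subset\alpha$ be a set of arcs such that every component of $\Sigma\setminus(\beta\cup\alpha^0)$ contains an interval of $\partial\Sigma$. Then the refinement can be chosen to move only curves of $\alpha\setminus\alpha^0$.
\end{lemma}

\begin{proof}
The condition holds for $\alpha^0=\emptyset$, so it suffices to prove the second assertion. Each boundary circle of each component of $\Sigma\setminus\alpha$ contains an interval of $\partial\Sigma$. We can therefore add arcs to $\alpha$, to be deleted at the end, so that these components are disks. Then all regions are disks, and the regions in one component form a tree.

Let the \emph{defect} be the sum of $-e(R)$ over the non-free regions with $e(R)<0$. Let $R$ be such a region; it has at least six sides. Take a shortest path from $R$ to a free region that crosses only $\alpha\setminus\alpha^0$. Choose a $\beta$-side $b$ of $R$ not adjacent to the side through which the path leaves. Push all curves met by the path along it, into $R$ and across $b$, as nested fingers.

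This cuts $R$ into two regions of total measure $e(R)+\frac12$. Every other non-free region on the path is cut into two, with the same total measure as before. All these pieces have at least four corners. The new regions beyond $b$ are rectangles and one bigon. The region entered by the fingertips loses $\frac12$.

If that region was free or a bigon, stop. Otherwise push the tips across another of its $\beta$-sides. This cuts it into two regions with at least four corners each, and restores their total measure. We are moving along a tree, so the process stops. The defect has then dropped by $\frac12$, and we conclude by induction.
\end{proof}

\begin{lemma}\label{lem-common}
Isotopic diagrams have a common refinement.
\end{lemma}

\begin{proof}
A generic isotopy is a sequence of elementary moves and their inverses. So it is enough to find a common refinement of two refinements of one diagram. Up to ambient isotopy, the first is a sequence of finger moves of $\alpha$ and the second a sequence of finger moves of $\beta$. One move of each kind can be performed simultaneously, with thin fingers along transverse paths. The result is obtained from each of the two diagrams by a single finger move. Now use induction on the lengths of the two sequences.
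\end{proof}

\begin{prop}\label{prop-refine}
Let $\D'$ be a refinement of $\D$, both being nice arc diagrams. Then $H(\D')\cong H(\D)$. The isomorphism respects sectors, and respects degrees when the generators of $\D$ are given the same degrees in both diagrams.
\end{prop}

\begin{proof}
The intermediate diagrams need not be nice. In any arc diagram let $d$ and $\rho_{jk}$ count the immersed bigons and rectangles of index one that have convex corners and avoid the free regions. For nice diagrams this is the earlier definition. Every immersed polygon has $\mu\ge1$.

Let an elementary move create a bigon from $y_1$ to $y_2$, with $y_1,y_2\in\alpha_i\cap\beta_j$. Assume that $d^2=0$ after the move. Let $h$ replace $y_2$ by $y_1$ in a generator containing $y_2$, and vanish on the other generators. Domains are unique, so there is no other bigon from $y_1$ to $y_2$. Cancelling this bigon gives a deformation retraction of $(\overline C,d)$ onto the span of the old generators. Its inclusion is $\iota=1+hd$, and its projection $\pi$ is the old component of $1+dh$.

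We claim that $\pi d\iota$ and $\pi\rho_{kk'}\iota$ are the operators of the old diagram. Follow an old polygon through the move. It persists unless the finger pushes its $\alpha_i$-side through its $\beta_j$-side. This happens at most once, since otherwise we would find a second bigon from $y_1$ to $y_2$. When it happens, the polygon breaks into one polygon with terminal corner $y_2$ and one with initial corner $y_1$, at least one of them a bigon. Conversely, every such pair glues to an old polygon. The indices satisfy $\mu=\mu_1+\mu_2-1$, so $\mu=1$ exactly when $\mu_1=\mu_2=1$. A rectangle cannot replace $y_1$ by $y_2$, so $h\rho_{kk'}h=0$. The claim follows. In particular $d^2=0$ before the move.

Composing these retractions gives a deformation retraction $(\iota,\pi,h)$ from $\overline C(\D')$ to $\overline C(\D)$ with $\pi u_j\iota=u_j$. Mark one point, away from the fingers, in each non-free region of $\D$. The domains occurring in $\iota,\pi,h,u_j$ have nonnegative multiplicities at the marked points. Their Euler measure is $-\frac12$ for $h$ and $0$ for the others.

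Let $W$ be a word in $h$ and the $u_j$ that contains $h$. Then $\pi W\iota$ is supported on positive domains of $\D$ of negative Euler measure, so it vanishes by (N1). Since $\iota\pi=1+dh+hd$ and $d$ commutes with $u_j$, it follows that $\pi u_j^N\iota=u_j^N$. Now apply the homological perturbation lemma to $\partial-d$. All terms of the transferred differential that contain $h$ vanish, and what remains is the differential of $\K(\D)$.
\end{proof}

\section{Heegaard diagrams}

\subsection{Spirals}

We now allow circles. A circle has weight $N$ and an arc has weight $1$, and the two families are assumed to have the same total weight. A \emph{presentation} is a nice diagram in which every circle touches $\partial\Sigma$ on both sides. A \emph{Heegaard diagram} is a diagram with no arcs.

\paragraph{The spiral diagram.} Replace each circle by $N$ parallel lines that spiral through a thin open annulus around it, from one side to the other. Call the result $\D_\infty$. Its new regions are rectangles. Generators, domains, sectors and degrees are defined as for arcs.

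In the universal cover of an annulus the lines are indexed by $L\in\mathbb Z$. A generator has a point at some position $p_L\in\mathbb R$ on the $L$-th line, where the circle has length one. Number the lines so that $p_L<p_{L+1}$ for the terminal corners of a thin rectangle. Of the two directions of spiraling we choose the one for which
\[
p_{L+N}=p_L+1 .
\]

A generator projects to a \emph{shape} $\m$. This is a multiset of crossings of $\D$, with multiplicities $m_y$, having $N$ points on each circle and one on each arc. Domains project to domains between shapes. These are again unique, because the circles are independent. On the shapes of a sector define $Q$, up to a constant, by letting $Q(\m')-Q(\m)$ be the right side of (\ref{eq-deg}), with points counted with multiplicity.

Let $\inv_\alpha(\y)$ be the number of pairs $L<M$ with $p_L>p_M$, modulo translation, summed over the $\alpha$-circles. Define $\inv_\beta(\y)$ in the same way, except that two points over the same crossing of $\D$ have equal positions and count as half an inversion.

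\begin{lemma}\label{lem-deg}
If $\y$ has shape $\m$, then $\deg\y=Q(\m)-2\,\inv_\alpha(\y)-2\,\inv_\beta(\y)$.
\end{lemma}

\begin{proof}
Let $D$ be a domain from $\y$ to $\y'$. Collapse the lines of one circle at a time, beginning with the $\alpha$-circles. This does not change $e(D)$. Take the point with position $p$ on the $L$-th line. The multiplicity of $D$ there exceeds the mean of the multiplicities on the two sides of the annulus by
\[
\pm\tfrac14\sum_M\sgn(M-L)\bigl(\sgn(p-p_M)-\sgn(p-p'_M)\bigr).
\]
Sum over $p=p_L$ and $p=p'_L$ and over $L$ modulo $N$, restricting $|L-M|$ by a large bound. The terms that compare a primed with an unprimed position cancel under $L\leftrightarrow M$. The rest is $\pm(\inv(\y)-\inv(\y'))$. A thin rectangle shows that the sign is $+$.
\end{proof}

For a given shape, the sector determines $p_1+\dots+p_N$ on each circle, again by independence. Hence \emph{only finitely many generators of a sector have degree above a given bound}.

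\paragraph{Truncation.} Let $\D$ be a presentation. Cut off each line after about $r$ turns in each direction, and lead its two ends to $\partial\Sigma$ at touches on the two sides of the circle. This gives a nice arc diagram $\D_r$. Its generators are generators of $\D_\infty$, with the same domains between them.

Every finite set of generators lies in some $\D_r$. So (N1), Proposition~\ref{prop-dunkl} and the definition of $\K$ carry over to $\D_\infty$. We define
\[
V(\D)=H(\D_\infty).
\]
In a fixed sector, $V(\D)$ agrees with $H(\D_r)$ in all degrees above a bound that tends to $-\infty$ as $r\to\infty$. The same is true if only one circle is truncated.

\begin{prop}\label{prop-euler}
Let $\HH$ be a presentation with no arcs and $g$ circles in each family. The Poincar\'e series of a sector of $V(\HH)$ is a rational function of $q$, regular at $\xi$. Its value there is
\[
c^{\,g}\sum_{\m}\frac{\xi^{Q(\m)}}{\prod_y[m_y]!},
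\]
where $\m$ runs over the shapes of the sector and $c\ne0$ depends only on $\ell$.
\end{prop}

\begin{proof}
The length generating function of the affine symmetric group is
\[
W(v)=\prod_{k=1}^{N-1}\frac{1+v+\dots+v^k}{1-v^k}.
\]
For a generator of shape $\m$ in the sector, first choose the $\beta$-positions. They range over the cosets of $\prod S_{m_y}$ in a product of $g$ affine symmetric groups. The $\alpha$-positions then range over a free orbit of such a product. By Lemma~\ref{lem-deg}, these generators contribute $q^{Q(\m)}W(q^{-2})^{2g}/\prod[m_y]!$ to the series of $\overline C$. So the series of $\K$ has the stated value, with $c=(1+\xi^{\ell-2})^NW(\xi^{-2})^2\neq0$.

It remains to pass to homology. The proof of Lemma~\ref{lem-nh} applies to each of the $N$ strips between cyclically consecutive lines. So for each circle the affine nilHecke algebra $\mathbb A$ acts on $C$. By Lemma~\ref{lem-deg}, a sector is generated under these actions by finitely many generators, namely those that start no thin rectangle.

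Let $\mathbb P\subset\mathbb A$ be Peterson's commutative subalgebra. It commutes with the dots, and its quotient by the dots is $H_*(\Omega SU(N))$; see~\cite{Lam}. By Bott's theorem this is a polynomial ring on generators of degrees $-2,\dots,-2(N-1)$. Peterson's basis theorem gives $\mathbb A\tau_{w_0}=\mathbb P\tau_{w_0}$ for the longest element $w_0\in S_N$. Since $\tau_{w_0}$ generates the unit ideal of $\NH_N$, the algebra $\mathbb A$ is a finitely generated $\mathbb P$-module.

The dots act nilpotently on $\overline C$, by Proposition~\ref{prop-dunkl}. Hence a sector of $\K$ is a complex of finitely generated modules over a polynomial ring with generators in degrees $-2k$, $1\le k<N$. All its subquotient modules have rational Poincar\'e series, regular at $\xi$. The series of $\K$ and of its homology differ by $1+q^\ell$ times such a series, and $1+\xi^\ell=0$.
\end{proof}

Let $\T$ be the punctured torus with two circles meeting once. It has one shape. Shifting the lines of a circle radially identifies all its sectors, and we write $V(\T)$ for any one of them. By the proposition, $V(\T)\ne0$.

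\subsection{Heegaard moves}

A \emph{tail} of a circle is a path from one of its sides to $\partial\Sigma$, disjoint from the rest of its family. Any diagram has a system of tails, one for each side of each circle and disjoint within each family. Pulling the circles along the tails and applying Lemma~\ref{lem-nice} gives a presentation.

For a generator $\y$ of $\D_\infty$, let $V(\D,\y)$ be the homology of its sector, graded by $\deg\y=0$. An isotopy \emph{fixes} $\y$ if it is supported away from the crossings in its shape. The finger moves of Lemmas~\ref{lem-nice} and~\ref{lem-common} can be made to fix $\y$.

\begin{prop}\label{prop-isotopy}
Two presentations of isotopic diagrams are connected by a chain of presentations in which consecutive terms either differ by a refinement or have the same spiral diagram. Consequently the vanishing of $V(\D)$ is an isotopy invariant, and $V(\D,\y)$ is invariant under isotopies fixing $\y$.
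\end{prop}

\begin{proof}
Presentations made with the same tails have a common nice refinement, by Lemmas~\ref{lem-common} and~\ref{lem-nice}. A refinement of presentations induces refinements of all truncations, so Proposition~\ref{prop-refine} applies to $V$.

Suppose that two systems of tails differ in one tail, and that the old and new tails are disjoint. Pull along both and refine. The result serves as a presentation for either system, and its spiral diagram does not depend on which touches are used.

Any two systems are connected by such replacements. Indeed, follow a tail of the second system from $\partial\Sigma$ to its first intersection with a tail of the first, and use this segment to shortcut the latter. This reduces the number of intersections. Once there are none, replace the tails one at a time.
\end{proof}

So $V(\D,\y)$ makes sense for any diagram. A \emph{lasso} of a circle $\gamma$ is the arc obtained by pulling a parallel copy of $\gamma$ along a tail and cutting it open at $\partial\Sigma$.

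\begin{lemma}\label{lem-lasso}
If a family contains a circle $\gamma$ and a lasso $\lambda$ of $\gamma$, then $V(\D)=0$.
\end{lemma}

\begin{proof}
Choose a presentation of $\D\setminus\lambda$ in which $\gamma$ is pulled along the tail of the lasso, and add $\lambda$ as a parallel copy. This is a presentation of $\D$. In $\D_r$ let the lines of $\gamma$ start at this touch.

Filter $\K(\D_r)$ by the total multiplicity along a radial segment that crosses the annulus at the touch. The associated graded complex counts polygons in the surface slit along this segment. The slit divides each line into turns, and these polygons keep each point on its turn.

Fix a turn on each of the $N$ lines and delete the other turns. Unless one of the chosen turns is the incomplete last one, they form $\ell$ parallel arcs together with $\lambda$. That summand is acyclic by Proposition~\ref{prop-vanish}. In a fixed sector, the degrees of the generators in the remaining summands tend to $-\infty$ as $r\to\infty$.
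\end{proof}

\begin{prop}\label{prop-arcslide}
Let $\D'$ be obtained from $\D$ by sliding an arc $b$ over a circle $\gamma$ of the same family, along a band away from $\y$. Then $V(\D',\y)\cong V(\D,\y)$.
\end{prop}

\begin{proof}
The arc $b$ contains one point of $\y$. Choose the tail of $\gamma$ that follows the band to $b$ and then runs along $b$ to an endpoint, without passing that point. Let $\lambda$ be its lasso. By an isotopy fixing $\y$, the new arc $b'$ becomes the concatenation of $b$ and $\lambda$, touching $\partial\Sigma$ at the junction.

Choose a presentation of $\D'$ that keeps this touch. Deleting $\lambda$ gives a presentation of $\D$. Deleting $b$ gives a presentation of the diagram with $\lambda$ in place of $b$.

One side of the junction is free. So a positive domain can move the point on $b'$ past the junction in one direction only. The generators with that point on $b$, and those with it on $\lambda$, therefore span a subcomplex and the quotient complex, in some order. These are the complexes of the two diagrams just described. The second is acyclic by Lemma~\ref{lem-lasso}.
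\end{proof}

\begin{thm}\label{thm-moves}
Let $\y$ be a generator for a Heegaard diagram $\HH$. A handle slide along a band away from $\y$ does not change $V(\HH,\y)$. A stabilization tensors it with $V(\T)$.
\end{thm}

\begin{proof}
Stabilize by taking the boundary connected sum with $\T$. No polygon crosses the connecting arc, so the complex is a tensor product. Other stabilizations differ from this one by isotopies and handle slides.

Let $\HH'$ be obtained by sliding $\alpha_1$ over $\alpha_2$. Draw the new circle so that it agrees with $\alpha_1$ except along the band and the parallel copy of $\alpha_2$. Then $\y$ is a generator for $\HH'$ as well. Choose two tails for $\alpha_1$ that avoid the band and this copy. They exist because the circles are independent and $\Sigma$ has no closed component. They are also tails for the new circle.

Using these tails, truncate only this circle, in both diagrams. This gives diagrams $\mathcal E_r$ and $\mathcal E'_r$ in which $\alpha_2$ is still a circle. The second is obtained from the first by sliding the strands that pass the foot of the band over $\alpha_2$, one at a time, beginning with the nearest. By Proposition~\ref{prop-arcslide}, $V(\mathcal E_r,\y)\cong V(\mathcal E'_r,\y)$. In any fixed degree, and for large $r$, these spaces are $V(\HH,\y)$ and $V(\HH',\y)$.
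\end{proof}

\subsection{Surface decompositions}

We use the terminology of balanced sutured manifolds from~\cite{Ju1,Ju2}. The circles of a sutured Heegaard diagram of $M$ are independent exactly when $H_2(M)=0$. Any two diagrams of $M$ are related by isotopies, handle slides and stabilizations~\cite[Proposition 2.15]{Ju1}. So when $H_2(M)=0$, the condition $V(\HH)\neq0$ depends only on $M$. We write it as $V(M)\ne0$.

A decomposing surface $S$ is \emph{good} if it has no closed component and each boundary circle meets both $R_+$ and $R_-$. Following~\cite{Ju2}, such a surface is represented by a subsurface $P\subset\Sigma$. The boundary of $P$ consists of arcs in $\sA$ and $\sB$ alternately, with short intervals of $\partial\Sigma$ between them, and
\[
\alpha\cap\sB=\beta\cap\sA=\emptyset .
\]
To obtain a diagram $\HH'$ of the decomposed manifold $M'$, remove $P$ and glue in two copies, $P_\sA$ along $\sA$ and $P_\sB$ along $\sB$. Lift $\alpha\cap P$ to $P_\sA$ and $\beta\cap P$ to $P_\sB$~\cite[Proposition 5.2]{Ju2}. The map $H_2(M')\to H_2(M)$ is injective, since $H_2(S)=0$.

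\begin{prop}\label{prop-decomp}
Let $M$ and $M'$ be balanced, with $H_2(M)=0$ and $S$ good. One can choose $\HH$ and $P$ so that $\HH$ and $\HH'$ are presentations. The generators with no point in $P$ then span a direct summand of $\K(\HH_\infty)$ isomorphic to $\K(\HH'_\infty)$.
\end{prop}

\begin{proof}
We first construct $\HH$. Let $P$ be a copy of $S$, with $\sA=\partial S\cap R_+$ and $\sB=\partial S\cap R_-$. Write $P$ as a collar of $\sA$ with bands attached. Let $a_k$ be the cores of the bands, extended to $\sA$, and let $b_k$ be the cocores.

Take any diagram $\Sigma''$ of the manifold obtained by decomposing along $-S$. Its surface $R_-$ contains a copy of $S$ meeting the suture in $\sA$, and its surface $R_+$ contains a copy meeting the suture in $\sB$. So there are copies of the $a_k$ in $\Sigma''$ disjoint from its $\alpha$-circles, and copies of the $b_k$ disjoint from its $\beta$-circles. Glue $P$ to $\Sigma''$ along $\sA$ and $\sB$. The two copies of each $a_k$ form a new $\alpha$-circle, and those of each $b_k$ a new $\beta$-circle. The new 2-handles attach the two faces of $P\times[0,1]$ to the two copies of $S$. We obtain a diagram $\HH$ of $M$ in which $P$ represents $S$.

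Every component of $\Sigma\setminus(\beta\cup\sA\cup\sB)$ contains an interval of $\partial\Sigma$. Inside $P$ the components are collars of $\sA$. Outside $P$ each of them contains a piece of $R_+(M)$ cut along the arcs $\partial S\cap R_+$, and every such piece meets the sutures of $M$.

Pull the $\beta$-circles along tails inside these components, and the $\alpha$-circles along tails that avoid $\sB$. Now apply Lemma~\ref{lem-nice} to the families $\alpha\cup\sB$ and $\beta\cup\sA$, with $\alpha^0=\sB$. Every non-free region of $\HH$ or $\HH'$ is a union of copies of non-free regions of the resulting nice diagram. So both are presentations.

The boundary of a domain has zero intersection number with $\sA$. Hence the number of points in $P$ is constant on each sector, and the generators with none span a direct summand. They correspond bijectively to the generators of $\HH'_\infty$. Immersed polygons of $\HH'_\infty$ project to immersed polygons of the same index.

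Conversely, take a polygon of $\HH_\infty$ with no corner in $P$, and a component $\Delta$ of the preimage of $P$. Each boundary circle of $\Delta$ maps entirely to $\sA\cup\alpha$ or entirely to $\sB\cup\beta$. No such circle lies in the interior of the polygon, since $\sA$ and $\sB$ consist of arcs. The polygon is a disk, so $\Delta$ has just one boundary circle. Therefore $\Delta$ lifts to exactly one of $P_\sA$ and $P_\sB$, and the polygon lifts uniquely. So $d$ and the $u_j$ agree on the two sides.
\end{proof}

\begin{thm}\label{thm-taut}
If $M$ is a taut balanced sutured manifold with $H_2(M)=0$, then $V(M)\ne0$.
\end{thm}

\begin{proof}
By Gabai's theorem~\cite{Ga}, in the form of~\cite[Theorem 8.2, Lemma 4.5]{Ju2}, there is a sequence of decompositions along good surfaces, through taut balanced sutured manifolds, from $M$ to a product. A product has a diagram with no curves, for which $V=\Bbbk$. Apply Proposition~\ref{prop-decomp} at each step.
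\end{proof}

\section{Knots}

\subsection{The invariant}

Let $\HH$ be a genus $g$ Heegaard diagram for a knot $K\subset S^3$, with basepoints $z$ and $w$. Removing disks around them gives a diagram on a surface $\Sigma$ for the knot complement with two meridional sutures. Let $\widehat\Sigma$ be $\Sigma$ with the disk at $w$ put back. The circles form a basis of $H_1(\widehat\Sigma)$.

Every shape is a sum $\mathbf x_1+\dots+\mathbf x_N$ of ordinary Heegaard Floer generators, by K\"onig's theorem on regular bipartite graphs. Put $A(\m)=\sum A(\mathbf x_i)$, where $A$ is the Alexander grading of~\cite{OS1}. This is well defined, because $A(\m')-A(\m)$ is the multiplicity at $w$ of the domain from $\m$ to $\m'$ in $\widehat\Sigma$.

Choose a presentation, and fix one sector of $\HH_\infty$ on $\widehat\Sigma$. Radial shifts of the lines identify all choices. This sector contains every shape, and it splits into sectors on $\Sigma$ according to the value of $A$. From now on $V(\HH)$ denotes the sum of their homologies. It is bigraded by $A$ and by the degree (\ref{eq-deg}), computed on $\widehat\Sigma$. We record these gradings by $t$ and $q$ respectively.

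\begin{thm}\label{thm-inv}
If $\HH$ and $\HH'$ are diagrams for $K$ of genera $g$ and $g'$, then
\[
V(\HH)\otimes V(\T)^{\otimes g'}\cong V(\HH')\otimes V(\T)^{\otimes g}
\]
as bigraded vector spaces, up to a shift of the $q$-grading. Hence $\PP_K=\PP_\HH/\PP_\T^{\,g}$ lies in $\mathbb Q(q)[t^{\pm1}]$ and is an invariant of $K$ up to a power of $q$.
\end{thm}

\begin{proof}
In the proof of Theorem~\ref{thm-moves}, choose the tails of $\alpha_1$ to end on the boundary circle around $z$. All diagrams in that proof then carry the bigrading. The isomorphisms used there, and in Proposition~\ref{prop-isotopy}, come from refinements and from inclusions of sets of generators. They therefore preserve the bigrading relative to any generator that survives the move. The Alexander grading of a surviving shape is unchanged, because this holds for ordinary generators. Rationality follows from Proposition~\ref{prop-euler}.
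\end{proof}

\subsection{The Euler characteristic}

\paragraph{The colored Alexander polynomial.} Let $\mathbb D$ be a disk with $n$ holes in a horizontal row. For $2\le i\le n$, let $a_i$ be the vertical arc from the southern boundary to the $i$-th hole. Let $b_i$ be a narrow U-shaped arc with both ends on the northern boundary, passing just below that hole.

On the configuration spaces of $\mathbb D$ take the rank one local system in which a half twist of two points has monodromy $-\zeta$, and a loop of one point around a hole has monodromy $t$. Let $\kk=(k_2,\dots,k_n)$ with $0\le k_i\le N$. Let $a^\kk$ be the cycle of configurations with $k_i$ points on $a_i$. Let $b^\kk$ be the product of $k_i$ parallel copies of each $b_i$. For a braid $\sigma$ put
\[
\sigma_\kk=\langle\sigma a^\kk,b^\kk\rangle/\langle a^\kk,b^\kk\rangle ,
\]
using the twisted intersection pairing.

By Martel's theorem~\cite{Ma}, $\sigma_\kk$ is the diagonal entry of $\sigma$ at the vector $v_0\otimes v_{k_2}\otimes\dots\otimes v_{k_n}$ in a tensor product of Verma modules. If the closure of $\sigma$ is a knot $K$, the partial trace that defines the colored Alexander polynomial becomes
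\begin{equation}\label{eq-ado}
\ADO_\ell(K;t)\doteq\sum_\kk\lambda^{k_2+\dots+k_n}\,\sigma_\kk ;
\end{equation}
see~\cite{MW,It}. Here $\doteq$ is equality up to powers of $\xi$ and $t$. The constant $\lambda$ comes from the pivotal element and is one of $\zeta^{\pm1}$. Formula (\ref{eq-ado}) fixes our variables. Other conventions differ by rescaling or inverting $t$, or by passing to the mirror image.

\begin{thm}\label{thm-ado}
The series $\PP_K$ is regular at $q=\xi$, and $\PP_K(\xi,t)\doteq\ADO_\ell(K;t)$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop-euler}, $\PP_K$ is regular at $\xi$, and
\[
\PP_K(\xi,t)\doteq Z(\HH):=([N]!)^g\sum_\m\frac{\xi^{Q(\m)}\,t^{A(\m)}}{\prod_y[m_y]!}
\]
for a presentation $\HH$. The sum $Z$ is unchanged by an elementary finger move. Indeed, consider the shapes with $m>0$ points on the two new crossings and the other points fixed. Their total contribution is proportional to $\sum_a(-\xi^{m-1})^a\genfrac[]{0pt}{}{m}{a}=0$. So we may compute $Z$ on any diagram of $K$.

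\emph{The diagram.} Glue a front copy and a back copy of $\mathbb D$ along the outer boundary and along the holes $2,\dots,n$. The first hole is $w$ on the front and $z$ on the back. Let $\alpha_i$ be the double of $a_i$. Let $\beta_i$ be the union of $\sigma^{-1}(b_i)$ on the front and $b_i$ on the back. The $\alpha_i$ bound disks in $\mathbb D\times[0,1]$, and the 2-handle along $\beta_i$ closes the $i$-th strand. So this is a diagram for $K$, of genus $n-1$.

Filling all holes in both copies gives a sphere. Two shapes are joined by a 2-chain $D_0$ in this sphere that vanishes at $z$. Let $\nu$ and $\bar\nu$ be its total multiplicities at the front and back holes.

The circle $\beta_i$ cuts off a pair of pants whose other boundary circles are a front hole and the $i$-th back hole. For this pair of pants $\pt+Ne=N-N=0$. Since $K$ is connected, each glued hole is joined to the disk at $w$ by a chain of such pants. In $D_0$, replace the disk in each glued front hole by this chain together with the disk at $w$. Replace the disk in each glued back hole by the negative of the same 2-chain. The result is the domain in $\widehat\Sigma$, so
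\begin{equation}\label{eq-sphere}
Q(\m')-Q(\m)=2\,\pt(D_0)+2Ne(D_0)-4N\bar\nu,\qquad A(\m')-A(\m)=\nu-\bar\nu .
\end{equation}
The right sides do not change when the disk bounded by some $\beta_i$ is added to $D_0$. We use them to define $Z$ for every braid, normalizing $Q$ and $A$ to vanish on the shape with all points on the back.

\emph{Comparison with the pairing.} Say that a shape has type $\kk$ if it has $k_i$ points on the front part of $\alpha_i$. Its other points lie at the crossings $a_i\cap b_i$ on the back. For two shapes of the same type we can take $D_0$ in the front copy.

To compute the pairing, replace $a_i$ by $k_i$ parallel copies and use the generators with $\inv_\alpha=0$. The braid traced by the boundary of a domain has writhe $\pt-e$~\cite{Ra,Li}. The product of the local intersection signs changes by $(-1)^{2e}$. The sign of the permutation cancels the minus sign in the monodromy $-\zeta$. So the contributions of two intersection points have ratio
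\[
(-1)^{2e}\,\zeta^{\pt-e}\,t^{\nu}=\xi^{2\pt+2Ne}\,t^\nu .
\]
Now sum over the positions on the copies of the $b_i$, using Lemma~\ref{lem-deg} for parallel arcs. This produces the factor $1/\prod[m_y]!$, times a constant depending on $\kk$. Hence the part of $Z$ of type $\kk$ equals $c_\kk\sigma_\kk$ for some $c_\kk$.

The factor $c_\kk$ does not depend on $\sigma$. To see this, make finger moves in a collar of the outer boundary, where $\sigma$ is the identity, so as to create a shape of type $\kk$ whose front points lie in the collar. The contributions of this shape to $Z$ and to the pairing are computed without reference to $\sigma$.

So take $\sigma=1$. There is one shape of each type. The two crossings of $\alpha_i$ and $\beta_i$ are the corners of a bigon in the sphere, lying east of $a_i$ and $b_i$. For each $j>i$ this bigon contains two holes and $N$ points of each shape, whose contributions to (\ref{eq-sphere}) cancel. We get $Q=\pm2N\sum k_i$ and $A=0$. Since $\genfrac[]{0pt}{}{N}{k}=1$ at $q=\xi$, it follows that
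\[
Z=\sum_\kk(\lambda')^{k_2+\dots+k_n}\sigma_\kk ,
\]
where $\lambda'$ is one of $\zeta^{\pm1}$ and is independent of $n$ and $\sigma$.

\emph{The constant.} Let $n=2$. For one of the two generators of the braid group, the front arcs meet in two points bounding a bigon around the first hole. The $q$-binomial theorem gives
\[
\sigma_k=\prod_{j=0}^{k-1}\bigl(1-(t\zeta^j)^{\epsilon}\bigr)
\]
for a fixed sign $\epsilon$. The sum $\sum_{k=0}^N\zeta^{-\epsilon k}\sigma_k$ has nonzero coefficients at both $t^\epsilon$ and $t^{\epsilon N}$, so it is not a monomial. But the closure is the unknot. So (\ref{eq-ado}) is a monomial, and so is $Z$, by Theorem~\ref{thm-inv} applied to the diagram with no curves. Therefore $\lambda=\zeta^\epsilon=\lambda'$.
\end{proof}

\subsection{The Seifert genus}

\begin{thm}\label{thm-genus}
The highest and lowest Alexander gradings in which $V(\HH)$ is nonzero are $\pm(\ell-1)\,g(K)$. In particular, $\PP_K$ is independent of $t$ only for the unknot.
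\end{thm}

\begin{proof}
Let $S$ be a Seifert surface of minimal genus, with either orientation. It is a good decomposing surface for the knot complement, and the decomposed manifold $M'$ is taut~\cite{Ga}. Choose $\HH$ and $P$ as in Proposition~\ref{prop-decomp}. An ordinary generator $\mathbf x$ satisfies
\[
A(\mathbf x)=\pm\bigl(g(K)-|\mathbf x\cap P|\bigr),
\]
where the sign is determined by the orientation of $S$; see the proofs of~\cite[Lemma 5.4 and Theorem 1.5]{Ju2}.

Every shape therefore has $\pm A(\m)\le N g(K)$, with equality exactly when it has no point in $P$. So the homology vanishes beyond this grading. In this grading it is nonzero, by Proposition~\ref{prop-decomp} and Theorem~\ref{thm-taut}. Apply this to both orientations of $S$, and use Theorem~\ref{thm-inv}.
\end{proof}

\paragraph{Further remarks.} The infinite dimension of $V(\HH)$ comes from the polynomial ring that acts on it in the proof of Proposition~\ref{prop-euler}. We expect $V(\HH)$ to be free over this ring, but we have not proved this. Freeness would lead to a finite-dimensional theory, as in the following statement.

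\begin{conj}
For every knot $K$ and every odd $\ell\geq 3$, the series $\PP_K(q,t)$ is a Laurent polynomial with nonnegative integer coefficients.
\end{conj}

We have worked in characteristic two to avoid signs, and this is why $\ell$ must be odd in Proposition~\ref{prop-vanish}. A version with signs should include even $\ell$, and for $\ell=2$ it should give back knot Floer homology.

\begin{thebibliography}{QRSW}

\bibitem[Ag]{Ag} M. Aganagic, Knot categorification from mirror symmetry, Part III: String theory origin, arXiv:2611.38377.

\bibitem[ADO]{ADO} Y. Akutsu, T. Deguchi, T. Ohtsuki, Invariants of colored links, \emph{J. Knot Theory Ramifications} 1 (1992).

\bibitem[CHT]{CHT} V. Colin, K. Honda, Y. Tian, Applications of higher-dimensional Heegaard Floer homology to contact topology, \emph{J. Topol.} 17 (2024).

\bibitem[CGP]{CGP} F. Costantino, N. Geer, B. Patureau-Mirand, Quantum invariants of 3-manifolds via link surgery presentations and non-semi-simple categories, \emph{J. Topol.} 7 (2014).

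\bibitem[CF]{CF} L. Crane, I. Frenkel, Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases, \emph{J. Math. Phys.} 35 (1994).

\bibitem[EQ]{EQ} B. Elias, Y. Qi, An approach to categorification of some small quantum groups II, \emph{Adv. Math.} 288 (2016).

\bibitem[FK]{FK} S. Fomin, A. N. Kirillov, Quadratic algebras, Dunkl elements, and Schubert calculus, in \emph{Advances in Geometry}, Progr. Math. 172 (1999).

\bibitem[Ga]{Ga} D. Gabai, Foliations and the topology of 3-manifolds, \emph{J. Differential Geom.} 18 (1983).

\bibitem[Gu]{Gu} P. Guicardi, On diagrammatic categorification of Verma modules I: Braiding, arXiv:2609.10941.

\bibitem[It]{It} T. Ito, A homological representation formula of colored Alexander invariants, \emph{Adv. Math.} 289 (2016).

\bibitem[Ju1]{Ju1} A. Juh\'asz, Holomorphic discs and sutured manifolds, \emph{Algebr. Geom. Topol.} 6 (2006).

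\bibitem[Ju2]{Ju2} A. Juh\'asz, Floer homology and surface decompositions, \emph{Geom. Topol.} 12 (2008).

\bibitem[KQ]{KQ} M. Khovanov, Y. Qi, An approach to categorification of some small quantum groups, \emph{Quantum Topol.} 6 (2015).

\bibitem[KR]{KR} M. Khovanov, L. Rozansky, Matrix factorizations and link homology, \emph{Fund. Math.} 199 (2008).

\bibitem[KM]{KM} A. N. Kirillov, T. Maeno, Extended quadratic algebra and a model of the equivariant cohomology ring of flag varieties, \emph{St. Petersburg Math. J.} 22 (2011); arXiv:0712.2580.

\bibitem[Lam]{Lam} T. Lam, Schubert polynomials for the affine Grassmannian, \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem[La]{La} R. Lawrence, Homological representations of the Hecke algebra, \emph{Comm. Math. Phys.} 135 (1990).

\bibitem[Li]{Li} R. Lipshitz, A cylindrical reformulation of Heegaard Floer homology, \emph{Geom. Topol.} 10 (2006).

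\bibitem[LV]{LV} D. L\'opez-Neumann, R. van der Veen, Genus bounds for twisted quantum invariants, preprint (2022).

\bibitem[MR]{MR} A. Manion, R. Rouquier, Higher representations and cornered Heegaard Floer homology, preprint (2020).

\bibitem[Ma]{Ma} J. Martel, A homological model for $U_q\mathfrak{sl}(2)$ Verma modules and their braid representations, \emph{Geom. Topol.} 26 (2022).

\bibitem[MW]{MW} J. Martel, S. Willetts, Unified invariant of knots from homological braid action on Verma modules, \emph{Proc. Lond. Math. Soc.} 128 (2024).

\bibitem[OSS]{OSS} P. Ozsv\'ath, A. Stipsicz, Z. Szab\'o, Combinatorial Heegaard Floer homology and nice Heegaard diagrams, \emph{Adv. Math.} 231 (2012); arXiv:0912.0830.

\bibitem[OS1]{OS1} P. Ozsv\'ath, Z. Szab\'o, Holomorphic disks and knot invariants, \emph{Adv. Math.} 186 (2004).

\bibitem[OS2]{OS2} P. Ozsv\'ath, Z. Szab\'o, Holomorphic disks and genus bounds, \emph{Geom. Topol.} 8 (2004).

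\bibitem[QRSW]{QRSW} Y. Qi, L.-H. Robert, J. Sussan, E. Wagner, Colored Khovanov homology theories at prime roots of unity, arXiv:2610.01122.

\bibitem[Ra]{Ra} J. Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University (2003).

\bibitem[SW]{SW} S. Sarkar, J. Wang, An algorithm for computing some Heegaard Floer homologies, \emph{Ann. of Math.} 171 (2010).

\bibitem[Wu]{Wu} H. Wu, A colored $\mathfrak{sl}(N)$ homology for links in $S^3$, \emph{Dissertationes Math.} 499 (2014).

\end{thebibliography}

\end{document}
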